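\documentclass[11pt]{amsart}
\usepackage{amssymb,latexsym}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{example}[theorem]{Example}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\K}{\mathcal K}
\newcommand{\HC}{H\mathfrak C}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\Sym}{\operatorname{Sym}}

\begin{document}

\title[Rational complex cycles and projectivity]{Rational complex cycles and projectivity of K\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a compact K\"ahler manifold is projective if its dual
K\"ahler cone has a rational interior point. This solves the
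Oguiso--Peternell problem in every dimension. Projectivity also follows
if the Hodge structure on the second cohomology is polarizable, or if
there is a submanifold with ample normal bundle. Finally, we disprove
Demailly's approximation conjecture for positive currents in bidimension
$(1,1)$.
\end{abstract}

\maketitle

\section{Introduction}

Let $(M,J)$ be a compact connected K\"ahler manifold of complex dimension
$n\geq 2$. The classes of K\"ahler forms make up an open convex cone
$\K\subset H^{1,1}(M)_{\R}$, and the classes in its closure
$\overline{\K}$ are called nef. By Kodaira's embedding theorem, $M$ is
projective exactly when $\K$ contains a rational class. In this note we
prove the corresponding statement for the following cone in homology.

\begin{definition}
A complex cycle is a closed positive current of bidimension $(1,1)$. The
cone of homology classes of complex cycles is denoted by
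$\HC\subset H_2(M;\R)$.
\end{definition}

The terminology is Sullivan's \cite{S}. The cone $\HC$ lies in the
subspace $H_{1,1}(M)_{\R}$ of real classes annihilating
$H^{2,0}(M)\oplus H^{0,2}(M)$, and its interior is always taken in this
subspace. It is dual to $\K$, and is also known as the dual K\"ahler
cone. Our motivation is a problem of Oguiso and Peternell
\cite{OP1,OP2}.

\begin{question}\label{OP}
Suppose the interior of $\HC$ contains a class in $H_2(M;\Q)$. How
algebraic is $M$? In particular, is $M$ projective?
\end{question}

For surfaces, projectivity was proved by Huybrechts \cite{H} and by
Oguiso and Peternell \cite{OP1}. Threefolds were first studied in
\cite{OP2}. The strongest results known to us are those of Lin
\cite{Lin}. Under the hypothesis of Question \ref{OP}, he shows that the
Albanese torus of $M$ is projective, that $M$ is projective if it is
Ricci-flat, and that $M$ has algebraic dimension at least $2$ if $n=3$.
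He also obtains projectivity for threefolds when the rational class is
interior to the smaller cone dual to the pseudoeffective cone. We answer
the question in general.

\begin{theorem}\label{main}
If the interior of $\HC$ contains a rational class $\gamma$, then $M$ is
projective. Moreover, $\gamma$ is a positive rational combination of
classes of curves.
\end{theorem}

Pairing with $\gamma$ is a morphism of Hodge structures
$H^2(M;\Q)\to\Q(-1)$. In section 3 we prove the theorem with any
polarizable Hodge structure as the target.

\begin{theorem}\label{general}
Let $\phi:H^2(M;\Q)\to W$ be a morphism to a polarizable rational Hodge
structure of weight $2$. If the kernel of $\phi_{\R}$ contains no nonzero
nef class, then $M$ is projective.
\end{theorem}

The polarization here is an abstract one, and need not be related to the
cup product.

\begin{cor}\label{equiv}
The following are equivalent.
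\begin{enumerate}
\item $M$ is projective.
\item The Hodge structure $H^2(M;\Q)$ is polarizable.
\item Every nonzero nef class has positive degree on some curve.
\end{enumerate}
\end{cor}

Our starting point is the comparison of tamed and compatible cones by Li
and Zhang \cite{LZ}. They treat both the duality with complex cycles and
the numerical conditions of Demailly and P\u aun \cite{DP} on the whole
of $H^2(M;\R)$, split into its $J$-invariant and $J$-anti-invariant
parts. This suits our problem, because $H^2(M;\R)$ is defined over $\Q$
while $H^{1,1}(M)_{\R}$ usually is not. From $\phi$ and finitely many of
the numerical conditions we build a rational function on $H^2(M;\R)$,
defined over $\Q$, with a critical point in $\K$. Its Hessian there is
positive in the invariant directions and negative in the anti-invariant
ones. The critical point is therefore isolated, and this forces it to lie
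in the real N\'eron--Severi space.

Two ingredients have precedents. Lehmann and Xiao \cite{LX} study a curve
class by optimizing the volume against it over the nef cone. Their
optimum may lie on the boundary, which our function is designed to
prevent. The last step is akin to an observation of Deligne used by
Voisin in \cite{V}: irreducible components of algebraic sets defined by
the cohomology ring are stable under the Hodge action of $\C^*$.

Oguiso and Peternell \cite{OP2} also raised the algebraicity question for
K\"ahler manifolds containing a curve with ample normal bundle. In
section 4 we answer it for submanifolds of any dimension.

\begin{theorem}\label{normal}
If $M$ contains a compact connected complex submanifold $Z$ with
$0<\dim Z<n$ and with ample normal bundle, then $M$ is projective.
\end{theorem}

In the same section we deduce a version of Kodaira's theorem for balanced
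metrics.

Finally, in section 5, we pass from homology classes to the cycles
themselves. Demailly \cite{D1} asked whether, on a projective manifold,
every closed strongly positive current of bidimension $(p,p)$ with class
in the real span of the Hodge classes is a weak limit of effective real
algebraic cycles. He proved this for $p=n-1$. Counterexamples were found
by Babaee and Huh \cite{BH} for $(n,p)=(4,2)$, and by Adiprasito and
Babaee \cite{AB} for $2\leq p\leq n-2$. These results leave open the case
$p=1$, and with it the case of threefolds.

\begin{theorem}\label{counter}
For every $n\geq 3$ there is a smooth rational projective $n$-fold with a
complex cycle whose class is a rational interior point of $\HC$, but
which is not a weak limit of positive combinations of curves.
\end{theorem}

\tableofcontents

\section{Some cones and polynomials attached to a K\"ahler manifold}

In this section we fix notation and determine the signs of certain
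Hessians.

\subsection{Type decomposition}

Write
$$V=H^2(M;\R)=V^+\oplus V^-,$$
where $V^+=H^{1,1}(M)_{\R}$ and $V^-=(H^{2,0}(M)\oplus H^{0,2}(M))_{\R}$.
For $t\in\C^*$, let $\rho(t)$ act on $H^{p,q}(M)$ as multiplication by
$t^{p-q}$. This is an action by automorphisms of the ring $H^*(M;\C)$.
Its fixed space in $V_{\C}$ is $H^{1,1}(M)$. The element $\rho(i)$ is the
involution induced by $J$, equal to $\pm 1$ on $V^{\pm}$. We put
$$NS_{\Q}=H^2(M;\Q)\cap H^{1,1}(M).$$

\begin{definition}
A polynomial or rational function on $V_{\C}$ is admissible if it is
$\rho$-invariant and has rational coefficients with respect to a basis of
$H^2(M;\Q)$.
\end{definition}

The action $\rho$ and the splitting $W_{\R}=W^+\oplus W^-$ make sense for
any rational Hodge structure $W$ of types $(2,0),(1,1),(0,2)$. Up to a
sign convention, a polarization of $W$ is a rational $\rho$-invariant
quadratic form which is positive definite on $W^+$ and negative definite
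on $W^-$. It restricts to a polarization of every Hodge substructure.

\subsection{Duality}

Let $\K^t\subset V$ be the cone of classes of symplectic forms taming
$J$. The first two assertions below are due to Sullivan, and the last to
Li and Zhang.

\begin{theorem}[\cite{S,LZ}]\label{tamed}
The cone $\HC$ is closed, $\K^t$ is the interior of its dual cone in $V$,
and $\K^t=\K+V^-$.
\end{theorem}

By the bipolar theorem, $\HC$ consists of the classes which vanish on
$V^-$ and are non-negative on $\overline{\K}$. Taking interiors gives

\begin{lemma}\label{interior}
A class $\gamma\in H_2(M;\R)$ is interior to $\HC$ if and only if it
vanishes on $V^-$ and is positive on $\overline{\K}\setminus\{0\}$.
\end{lemma}

A nef class $a$ contains a closed positive current, obtained as a weak
limit of K\"ahler forms. Hence, for any K\"ahler form $\omega$,
\begin{equation}\label{mass}
a\cdot[\omega]^{n-1}>0\qquad\hbox{for all } a\in\overline{\K}\setminus\{0\}.
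\end{equation}

\subsection{Volume polynomials}

By a subvariety we mean an irreducible closed analytic subset of positive
dimension, possibly $M$ itself. For a subvariety $Y$ of dimension $p$ set
$$P_Y(a)=\langle a^p,[Y]\rangle,\qquad a\in V_{\C}.$$
The class $[Y]$ is integral and pairs only with the $(p,p)$-component of
$a^p$. So $P_Y$ is admissible.

\begin{theorem}[{\cite[Theorem 0.1]{DP}}]\label{DP}
The cone $\K$ is a connected component of the set of $a\in V^+$ such that
$P_Y(a)>0$ for every subvariety $Y$.
\end{theorem}

\begin{cor}\label{boundary}
If $a\in\overline{\K}\setminus\K$, then $P_Y(a)=0$ for some subvariety
$Y$.
\end{cor}

\begin{proof}
All the numbers $P_Y(a)$ are non-negative. If they were all positive,
then $\K\cup\{a\}$ would be a connected subset of the set in Theorem
\ref{DP}, strictly larger than $\K$.
\end{proof}

We next separate the invariant and anti-invariant directions.

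\begin{lemma}\label{block}
Let $F$ be admissible and regular at $a\in V^+$. Then $dF_a$ vanishes on
$V^-$, and $V^+$ is orthogonal to $V^-$ with respect to $\Hess_aF$.
\end{lemma}

\begin{proof}
The involution $\rho(i)$ fixes $a$ and preserves $F$. Hence it preserves
$dF_a$ and $\Hess_aF$.
\end{proof}

\begin{lemma}\label{signs}
Let $a\in\K$, let $Y$ be a subvariety, and let $N$ be a positive integer.
Then $\Hess_a(P_Y^{-N})$ is positive semidefinite on $V^+$ and negative
semidefinite on $V^-$. For $Y=M$ it is definite on each of these
subspaces.
\end{lemma}

\begin{proof}
Near $a$ put $\ell=\log P_Y$. Then
\begin{equation}\label{chain}
\Hess_a(P_Y^{-N})(u,u)=P_Y(a)^{-N}\big(N^2\,d\ell_a(u)^2-N\Hess_a\ell(u,u)\big).
\end{equation}
By Lemma \ref{block}, $d\ell_a$ vanishes on $V^-$. So it suffices to show
that $\Hess_a\ell$ is non-positive on $V^+$ and non-negative on $V^-$,
and definite on both when $Y=M$. If $p=\dim Y=1$, then
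$\Hess_a\ell=-(d\ell_a)^2$ and we are done. If $p\geq2$, then
\begin{equation}\label{hess}
\Hess_a\ell(u,u)=p(p-1)\frac{\langle u^2a^{p-2},[Y]\rangle}{P_Y(a)}
-p^2\frac{\langle ua^{p-1},[Y]\rangle^2}{P_Y(a)^2}.
\end{equation}

Let $u\in V^+$, and write $u=sa+u_0$ with
$\langle u_0a^{p-1},[Y]\rangle=0$. The right side of \eqref{hess} becomes
$$-ps^2+p(p-1)\frac{\langle u_0^2a^{p-2},[Y]\rangle}{P_Y(a)}.$$
For $Y=M$ this is negative when $u\neq0$, by the Hodge--Riemann
relations. For general $Y$, take a resolution $\tilde Y\to Y$ with
$\tilde Y$ K\"ahler. On $\tilde Y$ the Hodge index inequality
$$(v^2b^{p-2})\,(b^p)\leq(vb^{p-1})^2$$
holds for real $(1,1)$-classes $v$ and K\"ahler classes $b$. By
continuity it holds for nef $b$. Applied to the pull-backs of $u_0$ and
$a$, it gives $\langle u_0^2a^{p-2},[Y]\rangle\leq0$.

Now let $u\in V^-$. Then $u=[\sigma+\bar\sigma]$ for a holomorphic
$2$-form $\sigma$. The last term of \eqref{hess} vanishes, and for a
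K\"ahler form $\omega$ in $a$ we have
$$\langle u^2a^{p-2},[Y]\rangle=2\int_{Y_{\rm reg}}\sigma\wedge\bar\sigma\wedge\omega^{p-2}.$$
The integrand is a positive constant times
$|\sigma|_{Y_{\rm reg}}|^2\,\omega^p$. So the integral is non-negative,
and it is positive if $Y=M$ and $u\neq0$.
\end{proof}

\section{Rational classes versus K\"ahler classes}

\subsection{Critical points of admissible functions}

\subsubsection{Nondegenerate critical points}
The following lemma is our source of rational $(1,1)$-classes.

\begin{lemma}\label{rigid}
Every nondegenerate critical point of an admissible rational function $F$
lies in $NS_{\Q}\otimes\C$.
\end{lemma}

\begin{proof}
Let $\Sigma\subset V_{\C}$ be the set of points where $F$ is regular,
$dF=0$ and $\det\Hess F\neq0$. It is a locally closed algebraic set
defined over $\Q$. By the inverse function theorem its points are
isolated, so it is finite. The connected group $\C^*$ preserves $\Sigma$,
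and therefore fixes each of its points. Thus $\Sigma\subset H^{1,1}(M)$.

Let $a\in\Sigma$. Since $\Sigma$ is finite and defined over $\Q$, the
coordinates of $a$ lie in a number field $L\subset\C$. Choose a basis
$\lambda_1,\dots,\lambda_d$ of $L$ over $\Q$, and write
$a=\sum_k\lambda_ke_k$ with $e_k\in H^2(M;\Q)$. For each of the $d$
embeddings $\tau:L\to\C$, the conjugate $\sum_k\tau(\lambda_k)e_k$ again
belongs to $\Sigma$, and so has type $(1,1)$. The matrix
$(\tau(\lambda_k))_{\tau,k}$ is invertible. Hence every $e_k$ has type
$(1,1)$.
\end{proof}

\subsubsection{A critical point in the K\"ahler cone}
Infinitely many subvarieties may be needed to cut out $\K$. However,
finitely many are enough to keep a minimum away from the boundary.

\begin{lemma}\label{barrier}
Let $q$ be an admissible quadratic form which is positive on
$\overline{\K}\setminus\{0\}$. Then there are subvarieties
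$Y_0=M,Y_1,\dots,Y_m$, positive rational numbers $c_0,\dots,c_m$ and a
positive integer $N$ such that
\begin{equation}\label{F}
F=q+\sum_{j=0}^m(c_jP_{Y_j})^{-N},
\end{equation}
restricted to $V^+$, has a local minimum at a point of $\K$.
\end{lemma}

\begin{proof}
The set $B=\{a\in\overline{\K}\mid q(a)\leq1\}$ is compact. Fix
$a_0\in\K$, scaled so that $q(a_0)<1/2$. For each subvariety $Y$ choose a
positive rational number $c_Y$ with $c_YP_Y(a_0)>1$.

By Corollary \ref{boundary}, the open sets $\{c_YP_Y<1\}$ cover the
compact set $B\setminus\K$. Let $Y_1,\dots,Y_m$ give a finite subcover,
and put $Y_0=M$ and $c_j=c_{Y_j}$. Then choose $N$ so large that
$$\sum_{j=0}^m\big(c_jP_{Y_j}(a_0)\big)^{-N}<\frac12.$$

Every term of \eqref{F} is a continuous function $B\to[0,+\infty]$. So
$F$ attains its minimum over $B$ at some point $a$, and
$F(a)\leq F(a_0)<1$. At each point of $B\setminus\K$ one of the terms
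$(c_jP_{Y_j})^{-N}$ exceeds $1$, so $a\in\K$. Also $q(a)\leq F(a)<1$.
Thus $B$ is a neighborhood of $a$ in $V^+$.
\end{proof}

\subsection{Criteria for projectivity}

Combining the two lemmas gives

\begin{prop}\label{quadratic}
Suppose there is an admissible quadratic form $q$ with
$$q\geq0\hbox{ on }V^+,\qquad q\leq0\hbox{ on }V^-,\qquad
q>0\hbox{ on }\overline{\K}\setminus\{0\}.$$
Then $M$ is projective.
\end{prop}

\begin{proof}
Let $F$ and its local minimum $a\in\K$ be given by Lemma \ref{barrier}.
The function $F$ is admissible. Its differential at $a$ vanishes on $V^+$
by minimality, and on $V^-$ by Lemma \ref{block}.

By Lemma \ref{signs} and the hypotheses on $q$, the Hessian at $a$ of
each term of \eqref{F} is non-negative on $V^+$ and non-positive on
$V^-$. For the term $j=0$ it is definite on both. Since the two subspaces
are orthogonal for $\Hess_aF$, this form is nondegenerate on $V$, and
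hence on $V_{\C}$.

By Lemma \ref{rigid}, the real class $a$ lies in $NS_{\Q}\otimes\R$. As
$\K$ is open in $V^+$, every class in $NS_{\Q}$ close enough to $a$ is
K\"ahler. Kodaira's theorem now applies.
\end{proof}

We can now prove the first three results of the introduction.

\begin{proof}[Proof of Theorem \ref{general}]
Replace $W$ by the image of $\phi$, and let $Q$ be a polarization of it.
Then $q=Q\circ\phi$ is admissible. Since
$\phi_{\R}(V^{\pm})\subset W^{\pm}$, we have $q\geq0$ on $V^+$ and
$q\leq0$ on $V^-$. On $V^+$ the form $q$ vanishes only along
$\ker\phi_{\R}$, so it is positive on nonzero nef classes. Apply
Proposition \ref{quadratic}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Lemma \ref{interior}, the form $q(a)=\langle a,\gamma\rangle^2$
satisfies the hypotheses of Proposition \ref{quadratic}. So $M$ is
projective.

By hard Lefschetz for an ample class and the Lefschetz $(1,1)$ theorem,
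the rational classes in $H_{1,1}(M)_{\R}$ are spanned by curves. By the
Hodge index theorem their real span $N_1$ is dual to $NS_{\Q}\otimes\R$.
Kleiman's theorem \cite[Section 1.4]{La} says that the closure of the cone of
curves in $N_1$ is dual to the closure of the ample cone. The latter lies
in $\overline{\K}$, so $\gamma$ is interior to the closed cone of curves.
By convexity it belongs to the cone of curves itself. Finally, a rational
point of a cone generated by rational vectors is a non-negative rational
combination of them.
\end{proof}

\begin{proof}[Proof of Corollary \ref{equiv}]
If $M$ is projective, the Lefschetz decomposition for an ample class
gives (2). By \eqref{mass}, a complete intersection curve gives (3).

If (2) holds, apply Theorem \ref{general} to the identity map.

If (3) holds, then by compactness of the unit sphere in $\overline{\K}$
there are finitely many curves such that each nonzero nef class is
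positive on one of them. Nef classes are non-negative on all curves. By
Lemma \ref{interior} the sum of these curves is interior to $\HC$, and
Theorem \ref{main} applies.
\end{proof}

\begin{example}
The word ``interior'' cannot be dropped from Theorem \ref{main}. On a
non-projective elliptic $K3$ surface, the fiber gives a nonzero rational
point of $\HC$. Its Poincar\'e dual is a nef class of degree zero on
every curve, as Corollary \ref{equiv} requires.
\end{example}

\section{Submanifolds and balanced metrics}

\subsection{Ample normal bundles}

Let $Z\subset M$ be a compact connected submanifold with $0<\dim Z<n$ and
normal bundle $N_Z$. Let $\pi:\tilde M\to M$ be the blow-up along $Z$.
The divisor $E=\pi^{-1}(Z)$ is the bundle of lines in $N_Z$, and we put
$$\zeta=c_1(\mathcal O_E(1))=-[E]|_E.$$
If $Z$ is a divisor, then $\pi$ is the identity and $E=Z$. A real
$(1,1)$-class is pseudoeffective if it contains a closed positive
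current. Such classes form a closed cone.

\begin{lemma}\label{notpsef}
If $N_Z$ is ample, then $Z$ is projective and $\zeta$ is not
pseudoeffective.
\end{lemma}

\begin{proof}
The line bundle $A=\det N_Z$ is ample, so $Z$ and $E$ are projective.
Choose positive integers $r,m$ such that $\Sym^rN_Z\otimes A^{-1}$ is
globally generated and $\zeta+m\pi^*c_1(A)$ is ample.

If $\zeta$ is pseudoeffective, then $2rm\zeta+m\pi^*c_1(A)$ is big. So
for some $l\geq1$ the bundle $\Sym^{2rml}N_Z^*\otimes A^{ml}$ has a
nonzero section. But $\Sym^{2rml}N_Z\otimes A^{-2ml}$ is globally
generated, being a quotient of a tensor power of
$\Sym^rN_Z\otimes A^{-1}$. Dualizing, we see that
$\Sym^{2rml}N_Z^*\otimes A^{ml}$ embeds in a direct sum of copies of
$A^{-ml}$. This has no nonzero sections, a contradiction.
\end{proof}

\subsubsection{Lelong numbers}
We write $dd^c=\frac{i}{2\pi}\partial\bar\partial$, and normalize Lelong
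numbers $\nu(\cdot,x)$ so that a smooth divisor has Lelong number $1$ at
its points. They do not decrease under holomorphic pull-back, provided
the potential does not become identically $-\infty$. On a fixed compact
K\"ahler manifold, the Lelong numbers of a closed positive
$(1,1)$-current are bounded by a constant times the norm of its class.

We need two results of Demailly. The first is mass concentration
\cite[Section 6]{D3}, whose proof we recall for real classes.

\begin{lemma}\label{concentrate}
Let $c\in\K$, $z\in M$ and $0<\tau<(c^n)^{1/n}$. Then $c$ contains a
closed positive current $R$ with $\nu(R,z)\geq\tau$.
\end{lemma}

\begin{proof}
Let $\omega_c$ be a K\"ahler form in $c$. On a closed coordinate ball
$U=\{|w|\leq1\}$ centered at $z$, write $\omega_c=dd^ch$ with $h\leq0$.
For $\delta>0$ put $\psi_\delta=\tau\log(|w|^2+\delta)$. Then
$\int_U(dd^c\psi_\delta)^n\leq\tau^n<c^n$. By Yau's theorem \cite{Y}
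there is a K\"ahler form $\omega_c+dd^c\varphi_\delta$, with
$\sup\varphi_\delta=0$, whose top power dominates $(dd^c\psi_\delta)^n$
on $U$.

On $\partial U$ we have $h+\varphi_\delta\leq0\leq\psi_\delta$. The
comparison principle gives $h+\varphi_\delta\leq\psi_\delta$ on $U$.
Along a sequence $\delta\to0$, the functions $\varphi_\delta$ converge in
$L^1$ to an $\omega_c$-plurisubharmonic function $\varphi$ with
$h+\varphi\leq\tau\log|w|^2$. Take $R=\omega_c+dd^c\varphi$.
\end{proof}

The second is regularization. A closed $(1,1)$-current has analytic
singularities if its local potentials have the form
$\lambda\log\sum_j|f_j|^2+O(1)$, with $\lambda>0$ and $f_j$ holomorphic.

\begin{theorem}[\cite{D2}]\label{regularize}
Let $R$ be a closed positive $(1,1)$-current on $M$, let $\omega$ be a
K\"ahler form, and let $\epsilon>0$. Then $R$ is cohomologous to a closed
$(1,1)$-current $R'$ with analytic singularities such that
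$R'\geq-\epsilon\omega$ and $\nu(R',x)\geq\nu(R,x)-\epsilon$ for all $x$.
\end{theorem}

\subsubsection{Restricting nef classes}
For divisor classes on a projective manifold and ample $N_Z$, the next
statement follows from a theorem of Ottem \cite{O}. We need it for
transcendental classes, and before $M$ is known to be projective.

\begin{prop}\label{restrict}
Suppose $\zeta$ is not pseudoeffective. If $a$ is nef and $a|_Z=0$, then
$a=0$.
\end{prop}

\begin{proof}
Assume $a\neq0$. Fix a K\"ahler form $\omega$, a point $z\in Z$ and a
point $e\in\pi^{-1}(z)$. Below, $\kappa$ and $C_i$ are positive constants
independent of $\epsilon>0$.

The class $a+\epsilon[\omega]$ is K\"ahler, and its volume is at least
$n\epsilon^{n-1}a\cdot[\omega]^{n-1}$. By \eqref{mass} and Lemma
\ref{concentrate}, it contains a closed positive current with Lelong
number at least $\kappa\epsilon^{1-1/n}$ at $z$. Apply Theorem
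\ref{regularize} and add $\epsilon\omega$. We obtain a closed positive
current $R$ in $a+2\epsilon[\omega]$, with analytic singularities, such
that
\begin{equation}\label{lower}
\nu(R,z)\geq\kappa\epsilon^{1-1/n}-\epsilon.
\end{equation}

Factor out the common vanishing order along $E$ of the functions
$f_j\circ\pi$ defining the singularities. This gives
$$\pi^*R=s[E]+S,$$
where $s\geq0$ and $S$ is a closed positive current whose potentials are
not identically $-\infty$ on $E$. Since $a|_Z=0$, the restriction $S|_E$
is a closed positive current in the class
$$2\epsilon\,\pi^*[\omega]|_E+s\zeta.$$
The class $\zeta$ has positive distance from the pseudoeffective cone of
$E$. Dividing by $s$ when $s>0$, we deduce that $s\leq C_1\epsilon$.
Hence the class of $S|_E$ has norm at most $C_2\epsilon$, and
$\nu(S|_E,e)\leq C_3\epsilon$. Therefore
$$\nu(R,z)\leq\nu(\pi^*R,e)=s+\nu(S,e)\leq s+\nu(S|_E,e)\leq(C_1+C_3)\epsilon.$$
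For small $\epsilon$ this contradicts \eqref{lower}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{normal}]
By Lemma \ref{notpsef}, $Z$ is projective, so $H^2(Z;\Q)$ is polarizable.
By the same lemma and Proposition \ref{restrict}, restriction to $Z$
kills no nonzero nef class. Apply Theorem \ref{general}.
\end{proof}

\begin{remark}
The proof uses only that $Z$ is projective and that $\zeta$ is not
pseudoeffective. So Theorem \ref{normal} holds under these weaker
hypotheses.
\end{remark}

\subsection{Balanced metrics}

A Hermitian form $\eta$ on a complex $n$-fold is balanced if
$d\eta^{n-1}=0$. A compact complex manifold is in Fujiki's class
$\mathcal C$ if it is bimeromorphic to a K\"ahler manifold.

\begin{cor}\label{balanced}
Let $X$ be a compact connected $n$-fold in class $\mathcal C$, with a
balanced metric $\eta$ such that $[\eta^{n-1}]$ is rational. Then $X$ is
Moishezon. If $X$ is K\"ahler, then it is projective.
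\end{cor}

\begin{proof}
Choose a composition of blow-ups $\mu:M\to X$ with smooth centers and
with $M$ K\"ahler. If $X$ is K\"ahler, take $\mu$ to be the identity. Let
$\gamma$ be Poincar\'e dual to $[\mu^*\eta^{n-1}]$. It is a rational
point of $\HC$, and by Theorem \ref{main} it suffices to show that it is
interior.

Let $a$ be nef with $\langle a,\gamma\rangle=0$, and let $R$ be a closed
positive current in $a$. The form $\mu^*\eta^{n-1}$ is strictly positive
off the exceptional locus, so $R$ is supported on that locus. Thus $R$ is
the current of an effective exceptional $\R$-divisor $D$, which has
non-negative degree on every curve.

The negativity lemma \cite[Lemma 3.39]{KM} now gives $D=0$. Its usual
proof applies since $\mu$ is projective. Indeed, if $D\neq0$, cut by
$k=\dim\mu(D)$ general local hypersurfaces through a general point of a
$k$-dimensional component of $\mu(D)$, and by $n-2-k$ general relatively
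very ample divisors. On the resulting surface $D$ restricts to a nonzero
effective exceptional divisor. This has negative square, which is
impossible. Hence $a=0$, and Lemma \ref{interior} applies.
\end{proof}

\begin{example}
The assumption that $X$ is in class $\mathcal C$ is needed. A compact
quotient of $SL(2,\C)$ by a lattice has a holomorphic coframe with
$d\theta_1=\theta_2\wedge\theta_3$ and its cyclic permutations. For
$\eta=i\sum\theta_j\wedge\bar\theta_j$ the form $\eta^2$ is exact, so its
class is rational. The quotient is not Moishezon, since the $\theta_j$
are not closed.
\end{example}

\section{Complex cycles versus curves}

By Theorem \ref{main}, a complex cycle in a rational interior class is
homologous to a positive combination of curves. We now show that it need
not be a limit of such combinations. For a projective manifold $X$, let
$\mathfrak A(X)$ be the weak closure of the convex cone generated by the
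currents of integration over curves.

\subsection{A rational threefold}

Let $Y_0\subset\mathbb P^3$ be a smooth quartic of Picard number one, and
let $\Gamma\subset Y_0$ be a smooth curve cut out by a quintic. Let $X$
be the blow-up of $\mathbb P^3$ along $\Gamma$. Write $h$ for the
pull-back of the hyperplane class and $E$ for the exceptional divisor.
The strict transform $\iota:Y\hookrightarrow X$ of $Y_0$ is isomorphic to
$Y_0$, and its class is $y=4h-[E]$. The classes $h$ and $y$ span
$H^2(X;\R)$. Since $[E]|_Y=5h|_Y$, we have
\begin{equation}\label{negative}
(y+h)|_Y=0.
\end{equation}
As $h^{1,1}(Y)=20$, there is a K\"ahler form $\beta$ on $Y$ whose class
is not proportional to $h|_Y$. Then $T=\iota_*\beta$ is a complex cycle
on $X$.

\begin{prop}\label{threefold}
The cycle $T$ does not belong to $\mathfrak A(X)$.
\end{prop}

\begin{proof}
The weak topology is metrizable on positive currents of bounded mass. So
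if $T\in\mathfrak A(X)$, there is a sequence of positive combinations of
curves converging to $T$. Write its terms as $\iota_*A_k+B_k$, where
$A_k$ is made of curves in $Y$ and no component of $B_k$ lies in $Y$. The
masses are bounded. After passing to a subsequence, $A_k$ converges to a
complex cycle $A$ on $Y$, and $B_k$ converges to a complex cycle $B$ on
$X$. Thus $T=\iota_*A+B$.

Both $h$ and $y$ are non-negative on each $B_k$, and hence on $B$. By
\eqref{negative}, $y+h$ vanishes on $T$ and on $\iota_*A$, and hence on
$B$. So $h$ and $y$ both vanish on $B$. This means that $B$ is
null-homologous, and therefore $B=0$ because $X$ is K\"ahler.

Every smooth form on $Y$ extends to $X$, so $\iota_*$ is injective on
currents. Hence $A=\beta$. But the class of each $A_k$ is proportional to
$h|_Y$, and so is the class of the limit $A$. This contradicts the choice
of $\beta$.
\end{proof}

\subsection{Interior classes}

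It remains to raise the dimension and to move the class into the interior
of the cone.

\begin{proof}[Proof of Theorem \ref{counter}]
Let $M=X\times\mathbb P^{n-3}$, and let $T'$ be the image of $T$ in a
slice $X\times\{x\}$. Push-forward to $X$ is weakly continuous, and sends
a curve to zero or to a positive multiple of a curve. So Proposition
\ref{threefold} gives $T'\notin\mathfrak A(M)$.

Let $\omega$ be a K\"ahler form on $M$. Since $\mathfrak A(M)$ is closed,
$T'+\epsilon\omega^{n-1}\notin\mathfrak A(M)$ for small $\epsilon>0$. By
\eqref{mass} and Lemma \ref{interior}, the class of this cycle is
interior to $\HC$. Both properties, as well as positivity, survive the
addition of a sufficiently small smooth closed real $(n-1,n-1)$-form.
Since $H^{2,0}(M)=0$, forms of this type represent all of
$H^{2n-2}(M;\R)$. We can therefore choose the small form so that the
resulting class is rational.
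\end{proof}

\end{document}
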